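\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Leb}{Leb}
\DeclareMathOperator{\dist}{dist}

\title[Optimal large deviation exponents]{Optimal large deviation exponents for Green's functions of multi-frequency operators}
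\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We improve the large deviation exponent in Liu's inductive estimate for Green's functions of non-self-adjoint matrices from $(\sigma-1+\delta)\delta/b-\ep$ to $\sigma-1+\delta-\ep$. We then prove the large deviation theorem with exponent $\sigma-\ep$ for Diophantine shifts and skew-shifts in all dimensions, at large coupling, when the level sets of the potential contain no algebraic curves. This gives the integrated density of states the modulus of continuity $\exp(-|\log\eta|^{1-\ep})$. The $\ep$ cannot be removed: for every Diophantine vector with at least two components, we construct an analytic Schr\"odinger operator with positive Lyapunov exponent whose integrated density of states is not H\"older continuous.
\end{abstract}

\maketitle

\section{Introduction}

Much of the spectral theory of quasi-periodic operators on $\ell^2(\Z^d)$, with phase in $\T^b$, rests on large deviation theorems \cite{BG,B05}. Such a theorem says that, outside a set of phases of measure $e^{-N^\zeta}$, the Green's function of a box of size $N$ is bounded by $e^{N^\sigma}$ and decays off the diagonal. The integrated density of states (IDS) then has the modulus of continuity $\exp(-|\log\eta|^{\zeta/\sigma-\ep})$, and the endpoint $\zeta=\sigma$ gives H\"older continuity. For $b=1$, H\"older continuity was proved by Goldstein and Schlag \cite{GS} when $d=1$ and the Lyapunov exponent is positive, and by Cao, Shi and Zhang \cite{CSZ} for all $d$ at large coupling.

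Less is known for $b\ge2$. When $d=1$, the method of \cite{GS} gives a ratio $\zeta/\sigma<1$, and it appears to have remained open whether the IDS is H\"older continuous. When $d=b=2$, large deviation theorems under arithmetic conditions on the frequencies are due to Bourgain, Goldstein and Schlag \cite{BGS} and to Bourgain and Kachkovskiy \cite{BK}. In higher dimensions, the theorems of Bourgain \cite{B07} and of Jitomirskaya, Liu and Shi \cite{JLS} exclude a set of frequencies that depends on the potential.

Liu \cite{L} made the multi-scale scheme quantitative. He showed that if a box of size $N$ has at most $N^{1-\delta}$ resonant sites, then one may take $\zeta=(\sigma-1+\delta)\delta/b-\ep$. For $d=1$ and almost every frequency, this gives $\zeta/\sigma$ close to $1/b^3$. The bound $\delta\approx1/b$ behind this number is close to optimal for general semi-algebraic sets when $b$ is large, since a hyperplane can contain $N^{(b-1)/(b+1)-\ep}$ points of an orbit \cite{LP}.

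Our first goal is to remove the factor $\delta/b$. We apply the matrix-valued Cartan argument of \cite{BGS,L} to the matrix conjugated by a Combes--Thomas weight \cite{CT}. One application then gives both the norm bound and the off-diagonal decay, which saves the factor $\delta$. The factor $1/b$ disappears when Cartan's estimate is used along lines, as in Brudnyi's inequality \cite{Br}.

Our second goal is to prove the sublinear bound with $\delta=1-\ep$, in every dimension and for every Diophantine frequency. Resonances correspond to integer points near a hypersurface. The determinant method of Bombieri--Pila \cite{BP} and Pila--Wilkie \cite{PW} shows that there are few of them, unless the bad set of phases contains an algebraic arc. We exclude such arcs by carrying the large deviation theorem along all algebraic curves of bounded degree. An induction of this kind along line segments was used in \cite{BK}.

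Finally, we show that the endpoint $\zeta=\sigma$ is false for every $b\ge2$. A distant resonance can change one Taylor coefficient of a localized eigenvalue, viewed as a function of the phase, by a prescribed amount. With two or more frequencies, arbitrarily many such resonances can be arranged at one energy, and the eigenvalue can be made flat to infinite order. Resonances were created inductively in \cite{WY} to obtain counterexamples for smooth cocycles. Our construction stays in the analytic class.

\section{Main results}

Write $|n|=\max_i|n_i|$ for $n\in\Z^d$, and let $\|x\|$ be the corresponding distance from $x$ to $\Z^b$. Fix $0<\ts\le1$ and put $\la n\ra=|n|^{\ts}$, which is subadditive. For a matrix $A$ on $\Z^d$ and a finite set $\Lambda$, let $A_\Lambda$ be the restriction to $\Lambda$ and $G_\Lambda=A_\Lambda^{-1}$. We do not assume that $A$ is self-adjoint. Its entries are $\Z^b$-periodic holomorphic functions satisfying
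\begin{equation}\label{decay}
|A(z;n,n')|\le Ke^{-c_1\la n-n'\ra}\qquad(n,n'\in\Lambda,\ |\Im z|<\rho).
\end{equation}

Fix a rate $0\le c\le(1-5^{-\ts})c_1$. We call $\Lambda$ \emph{$(t,c)$-good} at $z$ if $G_\Lambda(z)$ exists and
\[
|G_\Lambda(z;n,n')|\le e^{t-c\la n-n'\ra}\qquad\text{for all }n,n'\in\Lambda.
\]
We call a site $n\in\Lambda$ \emph{$B$-regular} at $z$ if some $u\in\C^\Lambda$ satisfies
\[
\sum_{n'}e^{c\la n'-n\ra}|u(n')|\le B,\qquad
\sum_{n'}e^{c\la n'-n\ra}|(A_\Lambda(z)u-\delta_n)(n')|\le\tfrac12 .
\]

\begin{theorem}\label{thmcartan}
There is $C=C(b,d,K,c_1,\ts)$ with the following property. Assume \eqref{decay}, and let $M\ge1$ and $B_2\ge B_1\ge\max\{2,|\Lambda|,1/\rho\}$. Suppose that
\begin{itemize}
\item[(i)] for every $x\in\T^b$, all but at most $M$ sites are $B_1$-regular;
\item[(ii)] for $x$ outside a set of measure $B_1^{-C}$, all sites are $B_2$-regular.
\end{itemize}
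Then for every $t>0$,
\[
\Leb\{x:\Lambda\text{ is not $(t,c)$-good at }x\}\le C|\Lambda|\exp\Big(-\frac{t}{CM\log B_2}\Big).
\]
\end{theorem}

Let $\cE_N^0$ be the family of elementary regions of \cite{L}. It consists of $[-N,N]^d$ and of the sets obtained from this cube by deleting a corner $\{\pm n_i>0\text{ for }i\in I\}$ with $\#I\ge2$. If $\Lambda\in\cE_N^0$ and $N\ge10\ell$, then for every $n\in\Lambda$ there is a translate $W$ of an element of $\cE_\ell^0$ such that
\begin{equation}\label{cover}
n\in W\subset\Lambda,\qquad\dist(n,\Lambda\setminus W)\ge\ell/2.
\end{equation}
Let $f$ be a measure preserving action of $\Z^d$ on $\T^b$, and assume
\begin{equation}\label{cov}
A(x;n+k,n'+k)=A(f^k(x);n,n').
\end{equation}
Following \cite{L}, property $P(\mu,\zeta,c_2)$ holds at size $N$ if there is $X_N\subset\T^b$ with $\Leb(X_N)\le e^{-N^\zeta}$ such that, for $x\notin X_N$ and $Q\in\cE_N^0$,
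\[
\|G_Q(x)\|\le e^{N^\mu},\qquad|G_Q(x;n,n')|\le e^{-c_2\la n-n'\ra}\ \text{ for }|n-n'|\ge N/10.
\]

\begin{theorem}\label{thmind}
Let $0<\mu<\ts$, $0\le1-\delta<\sigma<\ts$, $\zeta>0$, $0<c_2\le(1-5^{-\ts})c_1$ and $0<\ep<\sigma-1+\delta$. There is $C$ with the following property. Let $N_1$ be large, $N_2\ge N_1^C$ and $N_2^C\le N_3\le e^{N_1}$. Assume \eqref{cov}, and \eqref{decay} on $[-N_3,N_3]^d$ with $\rho\ge e^{-N_1}$. Suppose that $P(\mu,\zeta,c_2)$ holds at sizes $N_1$ and $N_2$, and that
\[
\#\{|n|\le N_3:f^n(x)\in X_{N_1}\}\le N_3^{1-\delta}\qquad\text{for all }x\in\T^b.
\]
Then $P(\sigma,\ \sigma-1+\delta-\ep,\ c_2-N_1^{-\vartheta_1}-N_3^{-\vartheta_2})$ holds at size $N_3$, where $\vartheta_1=(\ts-\mu)/2$ and $\vartheta_2=(\ts-\sigma)/2$.
\end{theorem}

\begin{remark}
Theorem 2.3 of \cite{L}, with the phase taken as a single block of variables, has $(\sigma-1+\delta)\delta/b-\ep$ as its second parameter. Its hypotheses imply ours. Indeed, the entries there decay for real $x$ and are bounded on a strip of width $r=\exp(-(\log(2N_3+2))^{K_1})$, where $\log N_3\le N_1^{1/(2K_1)}$. The three lines theorem gives \eqref{decay} with a larger $K$ and $\rho=r/N_3\ge e^{-N_1}$.
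\end{remark}

We next remove the hypothesis of a sublinear bound. Take $\ts=1$. Assume that $f^n(x)=\mathsf M_nx+\mathsf a_n\bmod\Z^b$, where $\mathsf M_n\in GL(b,\Z)$ and $\mathsf a_n\in\R^b$ are polynomial in $n$, and that
\begin{equation}\label{sep}
\|f^n(x)-x\|\ge\tau|n|^{-\kappa}\qquad(x\in\T^b,\ n\ne0).
\end{equation}
Let $S$ satisfy \eqref{cov}, with periodic holomorphic entries such that
\begin{equation}\label{S}
|S(z;n,n')|\le Ke^{-c_1|n-n'|}\quad\text{for }|\Im z|<(2+|n|+|n'|)^{-K}.
\end{equation}
Let $\cA$ be the space of bounded periodic holomorphic functions on a fixed strip $|\Im z|<\rho_0$, with the supremum norm. For $v\in\cA$ put
\[
H(x)=\lambda^{-1}S(x)+v(f^n(x))\delta_{nn'}.
\]
We call $v$ \emph{nondegenerate at $E$} if, for every algebraic curve $\Gamma\subset\C^b$, each real point of $\Gamma\cap\{v=E\}$ is an isolated point of that set. Proposition \ref{examples} gives examples.

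\begin{theorem}\label{thmopt}
Assume \eqref{sep} and \eqref{S}. Let $v_0\in\cA$ be nondegenerate at every point of a compact set $\mathcal K\subset\C$, and let $\ep>0$. There are $\lambda_0,N_0,r_0>0$ such that the following holds for $\lambda>\lambda_0$, $\|v-v_0\|_\cA<r_0$, $E\in\mathcal K$, $N\ge N_0$ and $\ep<\sigma<1$. For $x$ outside a set of measure at most
\[
e^{-N^{\sigma-\ep}},
\]
every $Q\in\cE_N^0$ is $(N^\sigma,c_1/2)$-good for $H(x)-E$.
\end{theorem}

For self-adjoint $H$, let $\nu(I)=\int\la\delta_0,1_I(H(x))\delta_0\ra\,dx$ be the density of states measure. The IDS is its distribution function. We call $\omega\in\R^b$ Diophantine if $\|k\cdot\omega\|\ge\tau|k|^{-\kappa}$ for all $k\in\Z^b\setminus\{0\}$. Vectors \emph{positively span} $\R^b$ if $0$ is interior to their convex hull.

\begin{theorem}\label{thmcounter}
Let $d=1$, $b\ge2$, and let $\omega$ be Diophantine. Let $v_0\in\cA$ be real on $\R^b$ and nondegenerate at $E_0\in\R$. Suppose that the gradients of $v_0$ at finitely many real points of $\{v_0=E_0\}$ positively span $\R^b$. For every $r_0>0$ and every sufficiently large $\lambda$, there is a real $v\in\cA$ with $\|v-v_0\|_\cA\le r_0$ such that
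\[
H(x)=\lambda^{-1}\Delta+v(x+n\omega)\delta_{nn'}
\]
satisfies
\[
\liminf_{\eta\to0}\frac{\log\nu([E_0-\eta,E_0+\eta])}{\log\eta}=0.
\]
\end{theorem}

Here $\Delta u(n)=u(n+1)+u(n-1)$. The hypotheses hold, for instance, for $v_0=\cos2\pi x_1+\cos2\pi x_2$ and $0<E_0<2$.

\begin{remark}
We do not know whether Theorem \ref{thmopt} holds for every non-constant $v_0$ when $d=1$. For such potentials we obtain only Corollary \ref{corall}. As in \cite{L}, the threshold $\lambda_0$ depends on $\ep$. Theorem \ref{thmcounter} produces a potential near $v_0$ and says nothing about $v_0$ itself.
\end{remark}

Section 3 lists applications. Theorems \ref{thmcartan} and \ref{thmind} are proved in Section 4. Section 5 contains the geometric lemmas, and Sections 6 and 7 prove Theorems \ref{thmopt} and \ref{thmcounter}. The applications are proved in Section 8. The letter $C$ denotes constants that may depend on the fixed parameters, but not on the scales or on $\lambda$.

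\section{Applications}

\subsection{Shifts: $d=1$, arbitrary potentials}

\begin{corollary}\label{corall}
Let $d=\ts=1$, and let $f^n(x)=x+n\omega$ satisfy \eqref{sep}. Let $A$ satisfy \eqref{cov} and the bound \eqref{S}. Suppose that $P(\mu,\zeta,c_2)$ holds at all large sizes, for some $\mu<1$, $\zeta>0$ and $0<c_2\le4c_1/5$. Then for $\kappa(b-1)<\sigma<1$ and small $\ep>0$, property $P(\sigma,\sigma-\kappa(b-1)-\ep,c_2-\ep)$ holds at all large sizes.
\end{corollary}

For almost every $\omega$, any $\kappa>1/b$ is admissible. The hypothesis is known for Schr\"odinger operators with positive Lyapunov exponent, and for long range operators at large coupling \cite[Section 3.1]{L}. In both cases, \cite[Theorem 2.5]{L} now gives the exponent $1/b-\ep$ in the modulus of continuity of the IDS, in place of $1/b^3-\ep$.

\subsection{Shifts and skew-shifts: arbitrary $d$ and $b$}

\begin{corollary}\label{corids}
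In Theorem \ref{thmopt}, let $H$ be self-adjoint and let $v_0$ be nondegenerate at every real $E$. For every $\ep>0$, all large $\lambda$ and all $v$ close to $v_0$,
\[
\sup_E\nu([E-\eta,E+\eta])\le\exp(-|\log\eta|^{1-\ep})\qquad\text{for small }\eta.
\]
\end{corollary}

The table compares the exponents of $|\log\eta|$, up to $\ep$, for such potentials. Here $\kappa$ is the Diophantine exponent used in \cite{L}.
\begin{center}
\begin{tabular}{l|c|c}
 & \cite{L} & Corollary \ref{corids}\\ \hline
shifts, $d=1$ & $1/(b^3\kappa^2)$ & $1$\\
skew-shifts, $d=1$ & $1/(4^{b-1}b^3\kappa^2)$ & $1$\\
shifts, $d=b=2$ & $(13/4-3\kappa)^2$, if $\kappa<13/12$ & $1$\\
shifts, $d=b\ge3$ & none & $1$
\end{tabular}
\end{center}
In the last two rows, $f^n(x)=(x_i+n_i\omega_i)_{i\le d}$, and \eqref{sep} asks only that each $\omega_i$ be Diophantine. To our knowledge, the last row is the first large deviation theorem for $d=b\ge3$ under a purely arithmetic condition on the frequencies.

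\begin{proposition}\label{examples}
A trigonometric polynomial is nondegenerate at $E$ if and only if it is not identically $E$ on any line $x+\R w$ with $x\in\R^b$ and $w\in\Z^b\setminus\{0\}$. In particular:
\begin{itemize}
\item[(a)] almost every real trigonometric polynomial of a given degree $q>b/2$ is nondegenerate at every $E$;
\item[(b)] $\sum_{j=1}^b2^j\cos2\pi x_j$ is nondegenerate at every $E$;
\item[(c)] $\sum_{j=1}^b\cos2\pi x_j$ is nondegenerate at $E$ if $|E|>b-2$.
\end{itemize}
\end{proposition}

\subsection{Failure at the endpoint}

\begin{corollary}\label{corsharp}
Take $r_0$ small in Theorem \ref{thmcounter}. Then the Lyapunov exponent of $H$ is positive near $E_0$. Neither it nor the IDS is H\"older continuous on any neighborhood of $E_0$. For every $\sigma\in(0,1)$ and $c_2>0$, property $P(\sigma,\sigma,c_2)$ for $H-E_0$ fails at infinitely many sizes.
\end{corollary}

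Thus $\ep$ cannot be removed from Theorem \ref{thmopt} or Corollary \ref{corids}. For the latter, take $v_0$ as in Proposition \ref{examples}(b) and $E_0$ slightly below its maximum.

\section{Multi-scale analysis}

We write $\B(z,r)$ for a Euclidean ball in $\C^b$.

\subsection{Regular sites}

\begin{lemma}\label{lemreg}
Let $0<\mu<\ts$, $\vartheta=(\ts-\mu)/2$ and $c+\frac12\ell^{-\vartheta}\le c'\le(1-5^{-\ts})c_1$. Let $n,W$ be as in \eqref{cover}. Suppose that $|G_W(n',n)|\le4e^{\ell^\mu}$ for all $n'\in W$, and that $|G_W(n',n)|\le4e^{\ell^\mu-c'\la n'-n\ra}$ for $|n'-n|\ge\ell/10$. If $\ell$ is large, then $n$ is $e^{C\ell}$-regular.
\end{lemma}

\begin{proof}
Let $u=G_W\delta_n$, extended by zero. Its weighted norm is at most $e^{C\ell}$, and $A_\Lambda u-\delta_n$ vanishes on $W$. Let $n''\in\Lambda\setminus W$ and $n'\in W$. If $|n'-n|<\ell/10$, then $\la n''-n'\ra\ge(1-5^{-\ts})\la n''-n\ra$. Otherwise we use the decay of $u$ and subadditivity. Together these give
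\[
|A_\Lambda u(n'')|\le C\ell^de^{\ell^\mu-c'\la n''-n\ra}.
\]
The weighted norm of $A_\Lambda u-\delta_n$ is therefore at most
\[
C\ell^de^{\ell^\mu}\sum_{|k|\ge\ell/2}e^{-\frac12\ell^{-\vartheta}\la k\ra}.
\]
This tends to zero because $\ts-\vartheta>\mu$.
\end{proof}

\begin{lemma}\label{lemdet}
Assume \eqref{decay}, and let $B\ge\max\{2,|\Lambda|,1/\rho\}$. If all sites are $B$-regular at $z$, then $\Lambda$ is $(\log2B,c)$-good at $z$.

Suppose instead that all but at most $M$ sites are $B$-regular at a real point $x_0$, where $M\ge1$. Then for each $n_0\in\Lambda$ there is a holomorphic function $g$ on $\B(x_0,B^{-C_0})$, with $|g|\le1$, such that:
\begin{itemize}
\item[(a)] if $g(z)\ne0$, then $|G_\Lambda(z;n,n_0)|\le4B^2|g(z)|^{-1}e^{-c\la n-n_0\ra}$ for all $n$;
\item[(b)] if $B'\ge B$ and all sites are $B'$-regular at $z$, then $|g(z)|\ge(B')^{-C_0M}$.
\end{itemize}
Here $C_0=C_0(b,d,K,c_1,\ts)$.
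\end{lemma}

\begin{proof}
Let $\Theta=\operatorname{diag}(e^{c\la n-n_0\ra})$ and $T(z)=\Theta A_\Lambda(z)\Theta^{-1}$. By \eqref{decay}, $\|T(z)\|\le C$ on the strip. Also
\[
T^{-1}(n,n_0)=e^{c\la n-n_0\ra}G_\Lambda(n,n_0).
\]
At a given point, form the matrix whose $n$th column is the vector $u$ for the site $n$ if $n$ is regular, and zero otherwise. Let $U$ be its conjugate by $\Theta$. By subadditivity,
\[
TU=I+F-P,\qquad\|U\|_{\ell^1\to\ell^1}\le B,\qquad\|F\|_{\ell^1\to\ell^1}\le\tfrac12,
\]
where $P$ is the projection onto the remaining sites. If $P=0$, then $\|T^{-1}\|_{\ell^1\to\ell^1}\le2B$. This proves the first assertion.

In the second case, $U(I+F)^{-1}$ is a right inverse of $T(x_0)$ on the kernel of $P(I+F)^{-1}$. This kernel has codimension at most $M$, and the $\ell^2$ norm of the right inverse is at most $2B^2$. Hence at most $M$ singular values of $T(x_0)$ are less than $1/(2B^2)$. Replacing them by $1$ gives a matrix $\Pi$ of rank at most $M$, with $\|\Pi\|\le1$ and $\|(T(x_0)+\Pi)^{-1}\|\le2B^2$. By Cauchy's estimate and a Neumann series, $R(z)=(T(z)+\Pi)^{-1}$ has norm at most $4B^2$ on $\B(x_0,B^{-C_0})$. Put
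\[
g=(5B^2)^{-M}\det(I-\Pi R).
\]
At most $M$ singular values of $I-\Pi R$ exceed $1$, and none exceeds $5B^2$. So $|g|\le1$, and $|g|$ is at most the smallest singular value. Since $T^{-1}=R(I-\Pi R)^{-1}$, we obtain (a). Since $(I-\Pi R)^{-1}=I+\Pi T^{-1}$, we have $|\det(I-\Pi R)|\ge(1+\|T^{-1}\|)^{-M}$. In the situation of (b), $\|T^{-1}\|\le2(B')^2$, and (b) follows.
\end{proof}

\subsection{Proof of Theorems \ref{thmcartan} and \ref{thmind}}

We use Cartan's estimate in one variable \cite[Lecture 11]{Lev}.

\begin{lemma}\label{lemcartan}
Let $g$ be holomorphic on the unit disc with $|g|\le1$. Suppose that $|g(w_1)|\ge e^{-\cM}$ for some $|w_1|\le1/2$, where $\cM\ge1$. Then $\{|w|\le1/2:|g(w)|<e^{-t}\}$ is covered by at most $C\cM$ discs whose radii sum to at most $Ce^{-t/(C\cM)}$.
\end{lemma}

\begin{proof}[\bf Proof of Theorem \ref{thmcartan}]
Put $r=B_1^{-C_0}$, and cover $\T^b$ by $O(r^{-b})$ real balls of radius $r/10$. Fix one of them and fix $n_0$. Let $g$ be given by Lemma \ref{lemdet} at the center of the ball. By (ii), the ball contains a point $x_1$ with $|g(x_1)|\ge B_2^{-C_0M}$. Apply Lemma \ref{lemcartan} to $w\mapsto g(x_1+rwe/2)$ for each real unit vector $e$, and integrate in polar coordinates about $x_1$. The part of the ball where $|g|<4B_1^2e^{-t}$ then has measure at most $Cr^b\exp(-t/(CM\log B_2))$. Now use Lemma \ref{lemdet}(a), and sum over the balls and over $n_0$.
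\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{thmind}]
Let $\Lambda\in\cE_{N_3}^0$, $c=c_2-N_1^{-\vartheta_1}$ and $B_i=e^{CN_i}$. By \eqref{cover}, \eqref{cov} and Lemma \ref{lemreg}, hypothesis (i) of Theorem \ref{thmcartan} holds with $M=(2N_1+1)^dN_3^{1-\delta}$. All sites are $B_2$-regular outside a set of measure $(2N_3+1)^de^{-N_2^\zeta}$, which gives (ii). With $t=N_3^\sigma/2$, the exceptional set has measure at most
\[
CN_3^d\exp\Big(-\frac{N_3^{\sigma-1+\delta}}{CN_1^dN_2}\Big)\le\exp(-N_3^{\sigma-1+\delta-\ep/2}).
\]
Finally, $|\Lambda|e^t\le e^{N_3^\sigma}$, and $t\le N_3^{-\vartheta_2}\la n-n'\ra$ for $|n-n'|\ge N_3/10$. Take the union over the finitely many $\Lambda$.
\end{proof}

\section{Semi-algebraic sets and algebraic curves}

\subsection{Counting orbit points}

A semi-algebraic set has degree at most $B$ if it is described by sign conditions on $s$ polynomials of degree at most $q$, with $sq\le B$. In a fixed number of variables, sets defined from it by a fixed first order formula have degree at most $CB^C$, and it has at most $CB^C$ connected components \cite{BPR}. A semi-algebraic set of dimension at most one and bounded degree lies on a complex algebraic curve of bounded degree.

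We also use the Yomdin--Gromov lemma in the form of \cite[Theorem 1]{BN}. For fixed $s$, a semi-algebraic subset of $[-1,1]^m$ of dimension at most $k$ and degree $B$ is the union of the images of at most $CB^C$ semi-algebraic maps defined on $(0,1)^k$, of degree at most $CB^C$ and $C^s$ norm at most $C$.

\begin{lemma}\label{lemcount}
Let $f$ be as in Theorem \ref{thmopt}. For every $\ep>0$ there are $D$ and $C$ with the following property. Let $X\subset[0,1]^b$ be semi-algebraic of degree at most $B$. Suppose that every connected subset of $X$ lying on an algebraic curve of degree at most $D$ has diameter less than $N^{-D}$. Then for every $x\in\T^b$,
\[
\#\{|n|\le N:f^n(x)\in X\}\le CB^CN^\ep.
\]
\end{lemma}

\begin{proof}
Let $m=d+b$. We may assume that $N$ is large, and it suffices to prove the bound with $m\ep$ in place of $\ep$. Take $x\in[0,1)^b$. Let $y_n\in[0,1)^b$ represent $f^n(x)$, and put $p_n=(n/N,y_n)\in[-1,1]^m$. The map
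\[
\Psi(u,y)=(Nu,\ \mathsf M_{Nu}x+\mathsf a_{Nu}-y)
\]
is a polynomial automorphism of $\R^m$ of bounded degree. Its coefficients are $O(N^{K_0})$ for some fixed $K_0\ge1$, and $\Psi(p_n)\in\Z^m$.

{\bf Step 1.} We claim that there is $C_1$ with the following property. If $Z\subset[-1,1]^m$ has dimension less than $k\le m$ and degree at most $B'$, then the points $p_n$ within $N^{-C_1}$ of $Z$ lie in at most $C(B')^CN^\ep$ algebraic sets of dimension less than $k$ and bounded degree.

For $k=1$ this is clear, since the $p_n$ are $1/N$-separated. Let $k\ge2$. For an integer $q$, put $L=\binom{q+k}{k}$ and $s=\lceil3mK_0q/\ep\rceil$. Choose $q$ so large that $s^{k-1}\le L/2$. Parametrize $Z$ by $C^s$ maps $\varphi$ on $(0,1)^{k-1}$, and divide their domains into cubes of side at most $h=N^{-\ep/m}$. This gives at most $C(B')^CN^\ep$ pieces. Take $C_1\ge s\ep/m$.

Fix a piece, and fix $k$ of the coordinates of $\Psi$. Evaluate the $L$ monomials of degree at most $q$ in these coordinates at any $L$ of the points $p_n$ that lie within $h^s$ of the piece. The resulting matrix has integer entries of size $O(N^{K_0q})$. Expand the monomials, composed with $\varphi$, by Taylor's formula to degree $s-1$. This shows that the matrix differs by $O(N^{K_0q}h^s)$ from one of rank at most $s^{k-1}\le L/2$. Its determinant is thus $O(N^{K_0qL}h^{sL/2})=o(1)$, and so it vanishes.

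Consequently, a nonzero polynomial of degree at most $q$ in the chosen coordinates vanishes at all $p_n$ near the piece. Do this for every choice of $k$ coordinates. The common zero set has dimension less than $k$, which proves the claim.

{\bf Step 2.} We show by induction on $k$ that, if $W\subset[-1,1]^m$ has dimension at most $k$ and bounded degree, then at most $CB^CN^{k\ep}$ indices $n$ satisfy $p_n\in W$ and $y_n\in X$. The constants $C$ and $D$ may depend on the bound for the degree. The case $k=0$ is clear, and the case $k=m$ is the lemma.

We may assume that $W$ is the image of one Lipschitz map $\varphi$ of bounded degree on $(0,1)^k$. Let $\psi$ be the $y$-component of $\varphi$. Put $U=\psi^{-1}(X)$ and $\eta=N^{-C_1-1}$. The relative boundary $\partial U$ has dimension less than $k$ and degree at most $CB^C$. The points $p_n=\varphi(u)$ with $\dist(u,\partial U)\le\eta$ are therefore handled by Step 1, with $Z=\varphi(\partial U)$, and the induction hypothesis.

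For every other $u\in U$, the part of the cube within distance $\eta$ of $u$ lies in $U$. The images under $\psi$ of segments in this part are connected subsets of $X$ on curves of bounded degree. Hence, for large $D$, the point $u$ belongs to
\[
U'=\{u:|\psi(u')-\psi(u)|\le N^{-D}\text{ whenever }|u'-u|\le\eta\}.
\]
The degree of $U'$ is bounded independently of $X$, $N$ and $D$. So $\psi(U')$ has boundedly many connected components. It is covered by $C\eta^{-k}$ sets of diameter $CN^{-D}$, so each component has diameter at most $C\eta^{-k}N^{-D}$. For large $D$ this is less than $\tau(2N)^{-\kappa}$. By \eqref{sep}, each component then contains $y_n$ for at most one $n$.
\end{proof}

\subsection{Cartan's estimate on algebraic curves}

For $X\subset\C^b$, let $\cH(X)$ be the infimum of the sums of the diameters of countable covers of $X$. It is subadditive, and it is at least the diameter when $X$ is connected.

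\begin{lemma}\label{lemcurve}
For each $D$ there is $c_D>0$ with the following property. Let $\Gamma$ be an algebraic curve of degree at most $D$, let $g$ be holomorphic on $\B(z_0,r)$ with $|g|\le1$, and let $\cM\ge1$. If
\[
\cH\big(\Gamma\cap\B(z_0,r)\cap\{|g|<e^{-\cM}\}\big)\le c_Dr,
\]
then for every $t\ge0$,
\[
\cH\big(\Gamma\cap\B(z_0,c_Dr)\cap\{|g|<e^{-t}\}\big)\le c_D^{-1}\cM^b\,r\,e^{-c_Dt/\cM}.
\]
\end{lemma}

\begin{proof}
Normalize so that the ball is $\B=\B(0,1)$. By the maximum principle, $\Gamma\cap\partial\B$ has real dimension at most one. Its degree is bounded, so it is covered by $C/s$ balls of radius $s$ centered on the sphere. A uniformly distributed unit complex linear form $w$ satisfies $|w(z)|\le2s$ at a given unit vector $z$ with probability at most $Cs^2$. Hence $|w|>s$ on $\Gamma\cap\partial\B$ with probability at least $1-Cs$. For a fixed small $s=s(b,D)$, we can therefore choose $b$ such forms whose determinant is bounded away from zero.

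For each of these forms, the map $w:\Gamma\cap\B\cap\{|w|<s\}\to\{|\zeta|<s\}$ is proper. Unless its domain is empty, it is a branched covering with at most $D$ sheets. The product $\hat g(\zeta)$ of the values of $g$ on the fiber over $\zeta$, with multiplicities, is holomorphic. It satisfies $|\hat g|\le1$ and $|\hat g(w(z))|\le|g(z)|$.

If $c_D<s/2$, some fiber over $|\zeta|\le s/2$ misses $\{|g|<e^{-\cM}\}$, and there $|\hat g|\ge e^{-D\cM}$. By Lemma \ref{lemcartan}, $w$ maps $\Gamma\cap\B(0,s/2)\cap\{|g|<e^{-t}\}$ into $C\cM$ discs of radius $Ce^{-t/(C\cM)}$. Using all $b$ forms, we cover this set by $(C\cM)^b$ balls of comparable radius.
\end{proof}

Put $\Omega=\{z\in\C^b:\Re z\in[0,1]^b\}$.

\begin{lemma}\label{leminit}
Let $v_0$ be nondegenerate at $0$. For each $D$ there is $C$ such that, whenever $\|v-v_0\|_\cA\le1/C$, $\deg\Gamma\le D$ and $t\ge0$,
\[
\cH\big(\Gamma\cap\Omega\cap\{|\Im z|\le1/C,\ |v|<e^{-t}\}\big)\le Ce^{-t/C}.
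\]
\end{lemma}

\begin{proof}
Suppose that $v_j,\Gamma_j,t_j$ violate the estimate with $C=j$. By compactness of the Chow variety, we may assume that the projective closures of the $\Gamma_j$ converge to an algebraic curve in the Hausdorff metric. Let $\Gamma_\infty$ be its affine part.

For $x_0\in[0,1]^b$, choose $r<\rho_0$ so that $v_0$ has no zero on $\Gamma_\infty\cap\overline{\B(x_0,r)}$ other than possibly $x_0$. For large $j$, the functions $|v_j|$ are then bounded below on $\Gamma_j\cap\B(x_0,r)\setminus\B(x_0,c_Dr/2)$, uniformly in $j$. So Lemma \ref{lemcurve} applies to $v_j/(1+\|v_0\|_\cA)$ with $\cM$ independent of $j$. Finitely many of the balls $\B(x_0,c_Dr)$ cover a complex neighborhood of $[0,1]^b$. Summing the resulting bounds contradicts the choice of $v_j,\Gamma_j,t_j$ for large $j$.
\end{proof}

\section{Proof of Theorem \ref{thmopt}}

The conclusion is uniform in a neighborhood of $v_0$. By compactness of $\mathcal K$ we may therefore treat a single energy, which we take to be $0$. Assume that $\ep<1/2$ and put $\ep_1=\ep/10$. Let $D$ be given by Lemma \ref{lemcount} for $\ep_1$. Fix a small $\theta<\ep_1/2$, to be specified below, and write
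\[
N_1=\lfloor N^{\theta^2}\rfloor,\qquad N_2=\lfloor N^\theta\rfloor,\qquad c(N)=c_1/2+N^{-1/4}.
\]
On $[-N,N]^d$, the matrix $A=H$ satisfies \eqref{decay} with $\rho=N^{-C}$. The affine maps $f^{\pm n}$ with $|n|\le N$ preserve degrees of curves, and they are $N^C$-Lipschitz.

Let $X_N$ be the set of $z$ with $|\Im z|\le e^{-N^{1/8}}$ at which some $Q\in\cE_N^0$ is not $(\sqrt N,c(N))$-good. We prove that for all $N$ above a large $N_*$,
\begin{equation}\label{claim}
\cH(\Gamma\cap X_N\cap\Omega)\le e^{-N^{1/4}}\qquad\text{whenever }\deg\Gamma\le D.
\end{equation}
By periodicity, the same bound then holds in each integer translate of $\Omega$.

{\bf Initial scales.} Let $N_*\le N\le N_0:=(2N_*)^{1/\theta^2}$, and let $\lambda$ be large in terms of $N_0$. If $|\Im z|\le e^{-N^{1/8}}$ and $|v(f^n(z))|\ge2e^{-\sqrt N}$ for all $|n|\le N$, a Neumann series shows that $z\notin X_N$. Lemma \ref{leminit}, applied to the curves $f^n(\Gamma)$, therefore bounds the left side of \eqref{claim} by $N^Ce^{-\sqrt N/C}$. This is enough for large $N_*$.

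{\bf The number of resonant sites.} Let $N\ge N_0$, and assume \eqref{claim} at $N_1$ and $N_2$. Truncating Fourier series and then Taylor series, we approximate the entries of $A$ on $[-N_1,N_1]^d$ by polynomials of degree $N_1^C$, within $e^{-N_1^2}$ on $[0,1]^b$. Let $X\subset[0,1]^b$ be the set where some $Q\in\cE_{N_1}^0$ is not $(\sqrt{N_1}+\log2,c(N_1))$-good for the approximating matrix. By Cramer's rule, $X$ is semi-algebraic of degree at most $N_1^C$, with $C$ independent of $\theta$. By the resolvent identity, $X\subset X_{N_1}$, and outside $X$ every such $Q$ is $(\sqrt{N_1}+\log4,c(N_1))$-good for $A$.

Since $e^{-N_1^{1/4}}<N^{-D}$, Lemma \ref{lemcount} applies to $X$. For $\theta$ small enough it gives
\begin{equation}\label{few}
(2N_1+1)^d\,\#\{|n|\le N:f^n(x)\in X\}\le N^{2\ep_1}\qquad(x\in\T^b).
\end{equation}
Use the rate $c=c(N)$, and put $B_i=e^{CN_i}$. By Lemma \ref{lemreg} with $\mu=1/2$, at every real point all but at most $M=N^{2\ep_1}$ sites of any $Q\in\cE_N^0$ are $B_1$-regular.

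{\bf Induction.} Put $r=e^{-2N_2^{1/8}}$, so that $r\le B_1^{-C_0}$. Fix a real $x_0$, a region $Q\in\cE_N^0$ and $n_0\in Q$. Let $g$ be given by Lemma \ref{lemdet}.

For $|n|\le N$, the map $f^n$ sends $\B(x_0,r)$ into the strip $|\Im z|\le e^{-N_2^{1/8}}$. Apply \eqref{claim} at size $N_2$ to the curves $f^n(\Gamma)$. By Lemma \ref{lemreg}, all sites of $Q$ are $B_2$-regular at every point of $\Gamma\cap\B(x_0,r)$ outside a set with
\[
\cH\le N^Ce^{-N_2^{1/4}}\le c_Dr.
\]
Outside this set, $|g|\ge e^{-\cM}$ with $\cM=N^{3\ep_1}$. Now apply Lemma \ref{lemcurve} with $t=\sqrt N/2$, followed by Lemma \ref{lemdet}(a). The set $\Omega\cap\{|\Im z|\le e^{-N^{1/8}}\}$ is covered by $O(r^{-b})$ balls $\B(x_0,c_Dr)$ with real centers. Summing over these balls, over $n_0$ and over $Q$, we get
\[
\cH(\Gamma\cap X_N\cap\Omega)\le N^Cr^{-b}\exp(-N^{1/2-4\ep_1})\le e^{-N^{1/4}}.
\]
This proves \eqref{claim}.

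{\bf Conclusion.} Apply \eqref{claim} to the lines parallel to a coordinate axis. By Fubini's theorem, $\Leb(X_{N_2}\cap[0,1]^b)\le e^{-N_2^{1/4}}$. So for $N\ge N_0$, Theorem \ref{thmcartan} applies with the above $M,B_1,B_2$ and with $t=N^\sigma$. The exceptional measure is at most $N^C\exp(-N^{\sigma-3\ep_1})\le e^{-N^{\sigma-\ep}}$. \qed

\medskip
For $d=1$ the proof also gives the following statement, with the same $\lambda_0,N_0,r_0$.

\begin{lemma}\label{leminterval}
For every real $x$, every interval of $N\ge N_0$ integers contains an $(N^\ep,c_1/2)$-good interval $J$ with $|J|\ge N^{1-\ep}$.
\end{lemma}

\begin{proof}
By \eqref{few}, there is a subinterval $J$ of this length with $f^n(x)\notin X$ for all $n\in J$. All its sites are $B_1$-regular for $\Lambda=J$. Apply the first part of Lemma \ref{lemdet}.
\end{proof}

\section{Proof of Theorem \ref{thmcounter}}

We take $E_0=0$ and write $h=\lambda^{-1}\le1$. All potentials in this section are real on $\R^b$. Since $\omega$ is Diophantine, there is $\delta_0\in(0,1)$ such that $N$ consecutive points of any orbit have discrepancy at most $CN^{-\delta_0}$. This follows from the Erd\H{o}s--Tur\'an--Koksma inequality \cite{DT}.

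\subsection{Interpolation along an orbit}

Put $\varrho(x)=\sum_i\sin^2\pi x_i$, so that $4\|x\|^2\le\varrho(x)\le b$. In the next lemma, $b\ge2$ is needed to obtain $\beta<1$.

\begin{lemma}\label{leminterp}
There is $\beta\in(0,1)$ such that the following holds for large $N$. Let $y,p\in\T^b$ and $Z=\{y+n\omega:|n|\le N\}\setminus\{p\}$. Then there is a real trigonometric polynomial $\chi_{y,p}$ that vanishes on $Z$ and satisfies
\[
\|\chi_{y,p}\|_\cA\le1,\qquad|\chi_{y,p}(p)|\ge e^{-N^\beta}\dist(p,Z)^2.
\]
\end{lemma}

\begin{proof}
Let $s=\tau(2N)^{-\kappa}/2$. At most one point $z_*\in Z$ is at distance less than $s$ from $p$. Remove it and add $p$, to obtain an $s$-separated set $Z'$. Every ball of radius $r=N^{-\delta_0/b}$ contains at most $M=CN^{1-\delta_0}$ points of $Z'$. Put $J=\lceil1/r\rceil$ and $L=\lceil CM\log N\rceil$. For $z\in Z'$ define
\[
\psi_z(x)=\prod_{i=1}^b\Big(\frac{\sin\pi J(x_i-z_i)}{J\sin\pi(x_i-z_i)}\Big)^{2L}
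\prod_{\substack{z'\in Z'\\0<\|z'-z\|\le r}}\frac{\varrho(x-z')}{\varrho(z-z')}.
\]
Then $\psi_z(z)=1$, and $|\psi_z(z')|\le4^{-L}(b/s^2)^M\le N^{-2}$ at all other $z'\in Z'$. So the matrix $(\psi_z(z'))$ has a bounded inverse. Some combination of the $\psi_z$ therefore equals $1$ at $p$ and $0$ on the rest of $Z'$, and its norm in $\cA$ is at most $e^{CJL}$. Multiply it by $\varrho(x-z_*)$, if $z_*$ exists, and normalize. Since $JL\le CN^{1-\delta_0(1-1/b)}\log N$, any $\beta\in(1-\delta_0(1-1/b),1)$ works.
\end{proof}

Fix
\[
\beta_j=\beta+j(1-\beta)/10,\qquad\ep=\min\{\beta,1-\beta\}/20.
\]
Decrease $r_0$ and take $\lambda$ large, so that Lemma \ref{leminterval} holds with this $\ep$ and $c_1=2$ whenever $\|v-v_0\|_\cA\le r_0$.

The \emph{corner entry} of $G_I$ is the entry joining the two ends of the interval $I$. It equals $\pm h^{|I|-1}/\det H_I$.

\begin{lemma}\label{lemcorner}
Let the phase be real and let $|I|=N$ be large. If $\|G_I\|\le e^{2N^\ep}$, then the corner entry of $G_I$ has modulus at most $e^{-N^{\beta_9}}$.
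\end{lemma}

\begin{proof}
Let $I=[1,N]$ and $\psi=G_I\delta_1$. Let $n$ be a middle point of the interval $J$ from Lemma \ref{leminterval}. The resolvent identity on $J$ gives $|\psi(n)|+|\psi(n+1)|\le Ce^{3N^\ep-|J|/3}$. Also
\[
H_I(\psi1_{(n,N]})=h\psi(n+1)\delta_n-h\psi(n)\delta_{n+1}.
\]
Hence $|\psi(N)|\le Ce^{5N^\ep-|J|/3}$. This suffices because $\beta_9<1-\ep$.
\end{proof}

\subsection{Configurations}

Let $G_N^+(y)$ and $G_N^-(y)$ be the Green's functions of $H(y)$ on $[1,N]$ and $[-N,-1]$. The Schur complement of $H_{[-N,N]}(y)$ at the origin is
\[
F_N(y)=v(y)-h^2G_N^+(y;1,1)-h^2G_N^-(y;-1,-1).
\]
Let $j^mF_N(y)$ be the Taylor polynomial of degree $m$ of $\xi\mapsto F_N(y+\xi)$. It depends only on the $m$-jets of $v$ at the points $y+n\omega$ with $|n|\le N$.

A \emph{configuration of size $N$} consists of a potential $v$ with $\|v-v_0\|_\cA\le r_0-2e^{-N^\beta}$, a finite set $Y\subset\T^b$, and integers $m_y\ge1$ for $y\in Y$. We require
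\begin{gather}
\|G_N^\pm(y)\|\le e^{N^\ep}\qquad(y\in Y),\label{conf1}\\
\|y-y'+n\omega\|\ge e^{-N^\beta}(1+|n|)^{-2}\qquad(y\ne y'\in Y,\ n\in\Z).\label{conf2}
\end{gather}
Its \emph{jets} are $J_y=j^{m_y}F_N(y)$. We call $y$ a \emph{donor with gradient $g$} if $m_y=1$ and $J_y=g\cdot\xi$ with $g\ne0$. From now on, constants may depend on $\#Y$ and on $m=\max m_y$.

\begin{lemma}\label{lemstep}
Let $(v,Y)$ be a configuration of size $N$.
\begin{itemize}
\item[(a)] Suppose that $N$ is large in terms of $\#Y$ and $m$, independently of $\lambda$. Then there is a configuration $(v',Y)$ of some size $N'\ge e^{N^\beta}$, with the same jets, such that $\|v'-v\|_\cA\le e^{-N^\beta}$ and $\|G_{N'}^\pm(y)\|\le\frac12e^{(N')^\ep}$ for all $y$.
\item[(b)] Let $y_*$ be a donor with gradient $g$, let $x\in Y\setminus\{y_*\}$, and put $k=m_x$. Let $a\ne0$ be real, with $a>0$ if $k$ is odd. Suppose that $N$ is also large in terms of $\lambda$, $g$ and $a$. Then the conclusion of {\rm(a)} holds with $Y\setminus\{y_*\}$ in place of $Y$ and with $J_x+a(g\cdot\xi)^k$ in place of $J_x$.
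\end{itemize}
\end{lemma}

\begin{proof}
Put $L=\lceil e^{N^{\beta_2}}\rceil$ and $N'=L^{\lceil3/\ep\rceil}$.

{\bf Step 1: adjusting jets.} In case (b), the discrepancy bound gives $n\in[L,2L]$ with $\|x+n\omega-y_*\|\le e^{-N^{\beta_1}}$. Replace $y_*$ by $x+n\omega$. Then \eqref{conf1} persists up to a factor $2$, and $j^1F_N(y_*)$ changes by at most $e^{-N^{\beta_1}+CN^\ep}$. In both cases, the points of
\[
Z=\{y+j\omega:y\in Y,\ |j|\le N\}
\]
are distinct and $e^{-2N^\beta}$-separated.

For $y\in Y$, the function $\prod_{y'\in Y}\chi_{y',y}^{m+1}$ has zero $m$-jet on $Z\setminus\{y\}$, and its modulus at $y$ is at least $e^{-CN^\beta}$. Multiplying it by a trigonometric polynomial of degree at most $m$, we can prescribe its $m$-jet at $y$. This gives a linear map $\Phi$ on tuples $p=(p_y)$ of real polynomials of degree at most $m_y$, with
\[
\|\Phi p\|_\cA\le e^{CN^\beta}|p|,
\]
such that $\Phi p$ has $m$-jet $p_y$ at $y\in Y$ and zero $m$-jet on $Z\setminus Y$. Adding $\Phi p$ to $v$ adds $p_y$ to $j^{m_y}F_N(y)$ and leaves $G_N^\pm(y)$ unchanged. In case (b), use this to restore the jet $g\cdot\xi$ at $y_*$. The cost is at most $e^{-N^{\beta_1}/2}$.

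{\bf Step 2: removing accidental resonances.} Consider the intervals $[1,N']$ and $[-N',-1]$ at each phase $y\in Y$. In case (b), omit those for $x$ and $y_*$, and take instead, at the phase $x$,
\[
I_-=[-N',-1],\qquad I_0=[1,n-1],\qquad I_+=[n+1,N'].
\]
Each interval has one block of $N$ sites (two for $I_0$) whose phases lie in $Z$. The Green's functions of these blocks are among the $G_N^\pm(y)$. Let $\mathcal F$ be the set of phases of all other sites. By \eqref{conf2} and the Diophantine condition, $\dist(\mathcal F,Z)\ge e^{-CN^{\beta_2}}$. Put
\[
\phi=\frac1{\#\mathcal F}\sum_{z\in\mathcal F}\ \prod_{y\in Y}\chi_{y,z}^{2m+2}.
\]
Then $\|\phi\|_\cA\le1$, the $m$-jets of $\phi$ vanish on $Z$, and $\phi\ge e^{-CN^{\beta_2}}$ on $\mathcal F$.

Replace $v$ by $v+s\phi$. For each interval $I$, take the Schur complement onto the sites outside the blocks. It is a real symmetric matrix, and its eigenvalues increase with $s$ at rate at least $e^{-CN^{\beta_2}}$. The set of $s$ for which some eigenvalue has modulus less than $e^{-N^{\beta_3}/2}$ thus has measure at most $e^{CN^{\beta_2}-N^{\beta_3}/2}$. So we can fix $s\in[0,e^{-N^{\beta_1}}]$ such that $\|G_I\|\le e^{N^{\beta_3}}$ for all the intervals $I$.

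{\bf Step 3: a fixed point.} Now add $\Phi p$ with $|p|\le e^{-N^{\beta_5}}$, and shift the phases by a complex $\xi$ with $|\xi|\le e^{-N^{\beta_4}}$. We still have $\|G_I\|\le2e^{N^{\beta_3}}$. The logarithmic derivative in $\xi$ of the determinant on an interval $I$ or a block is at most $C$ times its length times the norm of its Green's function. So the shift multiplies each corner entry by $1+O(e^{N^{\beta_4}/2}|\xi|)$. By Lemma \ref{lemcorner}, the corner entries of the blocks are at most $2e^{-N^{\beta_9}}$.

Define $\tilde F_y(\xi)$ as $F_N(y+\xi)$, but with the two blocks adjacent to $y$ replaced by the intervals $I$ that contain them. Thus $\tilde F_y(\xi)=F_{N'}(y+\xi)$, except for $y=x,y_*$ in case (b). For an interval $I$ with first block $[1,N]$,
\[
G_I(1,1)-G_{[1,N]}(1,1)=h^2G_{[1,N]}(1,N)^2G_I(N+1,N+1),
\]
and similarly at the other ends. By Cauchy's estimate,
\[
j^{m_y}\tilde F_y=J_y+p_y+O(e^{-N^{\beta_8}}),
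\]
with an error that is continuous in $p$. Let $J_y'(p)$ be any continuous targets with $J_y'(p)-J_y=O(e^{-N^{\beta_6}})$. Brouwer's theorem on the ball $|p|\le e^{-N^{\beta_5}}$ gives a $p$ such that
\begin{equation}\label{fixed}
j^{m_y}\tilde F_y=J_y'(p)\qquad\text{for all }y\in Y.
\end{equation}
The total change of $v$ is less than $e^{-N^\beta}$. Taking $J_y'=J_y$ proves (a).

{\bf Step 4: the new resonance.} In case (b), put $t(\xi)=h^2G_{I_0}(x+\xi;1,n-1)$. Eliminating the site $n$ gives
\begin{equation}\label{pole}
F_{N'}(x+\xi)=\tilde F_x(\xi)-\frac{t(\xi)^2}{\tilde F_{y_*}(\xi)}.
\end{equation}
We have $(h/C)^{2L}\le|t(0)|\le e^{-N^{\beta_8}}$. The lower bound comes from the determinant formula. The upper bound comes from
\[
G_{I_0}(1,n-1)=-hG_{[1,N]}(1,N)\,G_{I_0}(N+1,n-1).
\]
Let $\alpha=\alpha(p)$ be the real solution of $t(0)^2=a(-\alpha)^{k+1}$, taken positive when $k$ is odd. It is continuous in $p$, and $e^{-L^2}\le|\alpha|\le e^{-N^{\beta_7}}$. Put $R=\tilde F_{y_*}-j^1\tilde F_{y_*}$ and
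\[
W(\xi)=-\frac{t(\xi)^2}{\alpha+g\cdot\xi+R(\xi)}.
\]
Here $|R(\xi)|\le e^{CN^{\beta_4}}|\xi|^2$. Allowing constants to depend on $g$ and $a$, we have for $|\xi|\le|\alpha|/C$
\[
W(\xi)=-\frac{t(0)^2}{\alpha+g\cdot\xi}+O\big(t(0)^2e^{CN^{\beta_4}}\big).
\]
The term of degree $j$ in the first summand is $t(0)^2(-\alpha)^{-j-1}(g\cdot\xi)^j$. It equals $a(g\cdot\xi)^k$ for $j=k$, and its coefficients are $O(|\alpha|)$ for $j<k$. By Cauchy's estimate, the second summand contributes $O(|\alpha|e^{CN^{\beta_4}})$ to each coefficient of degree at most $k$. Hence
\[
j^kW=a(g\cdot\xi)^k+O(e^{-N^{\beta_6}}).
\]
We may therefore apply \eqref{fixed} with
\[
J_{y_*}'=\alpha+g\cdot\xi,\qquad J_x'=J_x+a(g\cdot\xi)^k-j^kW,
\]
and $J_y'=J_y$ at the other points. At the fixed point, \eqref{pole} reads $F_{N'}(x+\xi)=\tilde F_x+W$, whose $k$-jet is $J_x+a(g\cdot\xi)^k$. Finally, $\tilde F_{y_*}(0)=\alpha$ is the Schur complement of $H_{[1,N']}(x)$ at the site $n$. Therefore
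\[
\|G_{N'}^+(x)\|\le Ce^{2N^{\beta_3}}|\alpha|^{-1}\le\tfrac12e^{L^3}\le\tfrac12e^{(N')^\ep}.\qedhere
\]
\end{proof}

Part (b) uses up a donor. The next lemma supplies new ones, and it again needs $b\ge2$.

\begin{lemma}\label{lemcopy}
In a configuration of size $N$, let $y$ be a donor with gradient $g$ and $\|G_N^\pm(y)\|\le\frac12e^{N^\ep}$. If $N$ is large in terms of $g$ and $\#Y$, we can add to $Y$ a donor whose gradient is within $Ce^{-N^\ep}$ of $g$, without changing $v$.
\end{lemma}

\begin{proof}
On the complex ball of radius $e^{-N^\ep}/C$ about $y$, the bound \eqref{conf1} holds and $|F_N|\le Ce^{N^\ep}$. So $|\nabla F_N-g|\le Ce^{-N^\ep}$ within distance $e^{-4N^\ep}$ of $y$. By the implicit function theorem, the real zero set of $F_N$ there contains an arc of diameter at least $e^{-4N^\ep}/C$. The points excluded by \eqref{conf2} lie in balls whose diameters sum to at most $Ce^{-N^\beta}$. Since $\ep<\beta$, these balls do not cover the arc.
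\end{proof}

\subsection{An infinitely flat eigenvalue}

{\bf The first configuration.} Choose $Y=\{x,y_1,\dots,y_R\}$ in $\{v_0=0\}$ so that all the gradients $\nabla v_0(y)$ are nonzero and those at $y_1,\dots,y_R$ positively span $\R^b$. Move the points slightly, one at a time, along arcs in the level set. As in Lemma \ref{lemcopy}, we can arrange that $\|y-y'+n\omega\|\ge\tau_1(1+|n|)^{-2}$ for $y\ne y'$, with some $\tau_1>0$.

Fix a large $N$. The function $\phi_0=\prod_{y\in Y}\varrho(\cdot-y)$ has zero $1$-jet on $Y$. It is at least $N^{-C}$ at the points $y+n\omega$ with $0<|n|\le N$. So there is $s\in[0,1/N]$ such that $v=v_0+s\phi_0$ has modulus at least $N^{-C'}$ at all these points. For large $\lambda$, \eqref{conf1} follows, and $j^1F_N(y)=\nabla v_0(y)\cdot\xi+o(1)$ as $\lambda\to\infty$. Remove the error with the map $\Phi$. We obtain a configuration in which each $y\in Y$ is a donor with gradient $\nabla v_0(y)$. Now fix $\lambda$.

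{\bf The induction.} Repeating Lemma \ref{lemstep}(a) makes the size as large as we wish and preserves all jets. We do this before each of the operations below, so the size is always large enough. The points $y_1,\dots,y_R$ remain donors throughout.

First, we can add a donor with any prescribed gradient $e\ne0$. By Lemma \ref{lemcopy}, add a donor $y$ with some gradient $g$. Add $R$ further donors, whose gradients $g_1,\dots,g_R$ are so close to those of $y_1,\dots,y_R$ that they positively span. Write $e-g=\sum a_ig_i$ with all $a_i>0$. Then $R$ applications of Lemma \ref{lemstep}(b), with $k=1$, change the jet at $y$ to $e\cdot\xi$.

Next, suppose that $j^{k-1}F_N(x)=0$, as is the case at the start for $k=1$. Set $m_x=k$. Then $J_x$ is homogeneous of degree $k$. Powers of linear forms span the homogeneous polynomials, so we can write
\[
-J_x=\sum_ia_i(e_i\cdot\xi)^k,\qquad a_i\ne0,\ e_i\ne0.
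\]
For odd $k$, we change the signs of the $e_i$ to make all $a_i$ positive. For each $i$, add a donor with gradient $e_i$ and apply Lemma \ref{lemstep}(b) at $x$. The result is a configuration with $j^kF_N(x)=0$.

Let $v_k$ be its potential and $N_k$ its size, which we take large in terms of $k$. The $v_k$ converge in $\cA$ to a real potential $v$, with $\|v-v_0\|_\cA\le r_0$ and $\|v-v_k\|_\cA\le2e^{-N_k^\beta}$.

{\bf The density of states.} Fix $k$, put $N=N_k$, and let $F_N$ and $G_N^\pm$ refer to $v_k$. For complex $|\xi|\le e^{-2N^\ep}$ we have $\|G_N^\pm(x+\xi)\|\le2e^{N^\ep}$ and $|F_N(x+\xi)|\le Ce^{N^\ep}$. By the Schwarz lemma,
\[
|F_N(x+\xi)|\le Ce^{-(2k+1)N^\ep}\qquad\text{for }|\xi|\le e^{-4N^\ep}.
\]
For real $\xi$ in this ball, put
\[
\psi=\delta_0-hG_N^+(x+\xi)\delta_1-hG_N^-(x+\xi)\delta_{-1}.
\]
The operator with potential $v_k$ and phase $x+\xi$ maps $\psi$ to
\[
F_N(x+\xi)\delta_0+h\psi(N)\delta_{N+1}+h\psi(-N)\delta_{-N-1}.
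\]
Lemma \ref{lemcorner} bounds the last two terms. Put $\eta=e^{-2kN^\ep}$. Since $\|\psi\|\ge1$ and $\ep<\beta$, the operator $H$ with the limiting potential $v$ satisfies $\|H(x+\xi)\psi\|\le\frac12\eta\|\psi\|$.

So at least $3/4$ of the spectral mass of $\psi$ lies in $[-\eta,\eta]$. As $\psi$ is supported in $[-N,N]$,
\[
\sum_{|n|\le N}\la\delta_n,1_{[-\eta,\eta]}(H(x+\xi))\delta_n\ra\ge\tfrac34.
\]
Integrating over $\xi$ and using covariance, we get
\[
\nu([-\eta,\eta])\ge\frac{e^{-4bN^\ep}}{CN}\ge\eta^{3b/k}.
\]
Let $k\to\infty$. \qed

\section{Proof of the results in Section 3}

\begin{proof}[\bf Proof of Corollary \ref{corall}]
Take $N_3=N$, $N_2=\lfloor N^\theta\rfloor$ and $N_1=\lfloor N^{\theta^2}\rfloor$ with $\theta$ small. As in Section 6, there is a semi-algebraic set $X\subset X_{N_1}$ of degree $B\le N_1^C$, outside which the entries of the Green's function obey the bounds of property $P$ up to a factor $4$. Theorem 1.2 of \cite{LP} states that, under \eqref{sep} and if $\Leb(X)<N^{-2\kappa b}$, at most $CB^CN^{\kappa(b-1)}$ of any $N$ consecutive orbit points lie in $X$. Lemma \ref{lemreg} allows the factor $4$. So the proof of Theorem \ref{thmind} applies with $1-\delta=\kappa(b-1)+\ep/2$.
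\end{proof}

\begin{proof}[\bf Proof of Corollaries \ref{corids} and \ref{corsharp}]
Let $\eta_N=e^{-2N^\sigma}$ and $I=[E-\eta_N,E+\eta_N]$. Suppose that the cube $Q=[-N,N]^d$ is $(N^\sigma,c_1/2)$-good for $H(x)-E$, and put $u=G_Q\delta_0$. Then $\|u\|\le Ce^{N^\sigma}$ and $\|(H-E)u-\delta_0\|\le e^{-N/C}$. Hence $\|1_I(H)\delta_0\|\le Ce^{-N^\sigma}$. Integrating over $x$ gives
\begin{equation}\label{ids}
\nu(I)\le\Leb\{x:Q\text{ is not good}\}+Ce^{-2N^\sigma}.
\end{equation}
Corollary \ref{corids} follows from Theorem \ref{thmopt}, applied with $\sigma=1/2$ and with $\ep/4$ in place of $\ep$.

For $S=\Delta$, the same argument proves \eqref{ids} with goodness understood as in property $P$. If $P(\sigma,\sigma,c_2)$ held for $H-E_0$ at all large sizes, we would get $\nu([E_0-\eta,E_0+\eta])\le C\eta^{1/2}$. This contradicts Theorem \ref{thmcounter}.

For $E$ near $E_0$, Theorem \ref{thmopt} with $c_1=2$ shows that the corner entry on $[-N,N]$ is at most $e^{\sqrt N-2N}$ for most phases. Up to a fixed factor, its reciprocal is an entry of the transfer matrix. So the Lyapunov exponent is at least $1$. Finally, by the Thouless formula, H\"older continuity of the Lyapunov exponent near $E_0$ would imply that of the IDS \cite[Section 10]{GS}.
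\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{examples}]
The condition is clearly necessary. Conversely, suppose that $v=E$ on a branch of an irreducible curve $\Gamma$ through a real point $x$. Let $V\neq0$ be the smallest subspace of $\C^b$ defined over $\mathbb Q$ such that $\Gamma\subset x+V$. Let $z_1,\dots,z_r$ be coordinates on $V$ with respect to a basis of $V\cap\Z^b$. As functions on $\Gamma$, they are linearly independent over $\mathbb Q$ modulo constants.

By Ax's theorem \cite{Ax}, the field generated by the $z_j$ and the $e^{2\pi iz_j}$ has transcendence degree at least $r+1$ over $\C$. The $z_j$ contribute only one, so the exponentials are algebraically independent. Hence $v=E$ on $x+V$, which contains a line of the stated form.

For (a), fix $w$ and an index $i$ with $w_i\ne0$. The Fourier modes $e^{2\pi ilx_i}$, $1\le l\le q$, have distinct frequencies on the line $x+\R w$. So constancy on that line imposes at least $2q>b$ independent real linear conditions on the coefficients. The union over $x\in\T^b$ and over the countably many $w$ has measure zero.

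For (b), the highest frequency on the line cannot cancel, because $2^j>\sum_{1\le i<j}2^i$. For (c), constancy on the line forces at least two $w_j$ to be nonzero. Averaging over the line then gives $|E|\le b-2$.
\end{proof}

\end{document}
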